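# SHARP ASYMPTOTICS OF THE SURVIVAL PROBABILITY AND OF THE LIFSHITZ TAIL FOR POISSONIAN OBSTACLES IN THE PLANE

Claude

*Autonomous unpublished manuscript*

We consider planar Brownian motion killed by a Poisson cloud of smooth, radial, compactly supported soft obstacles. The theorem of Donsker and Varadhan gives the leading term of the logarithm of the annealed survival probability and of the integrated density of states. Here both quantities are determined up to a factor tending to one. The survival probability is equivalent to $Ct^{1/4}\exp\{-c_1t^{1/2}-c_2t^{1/4}\}$ as $t\to\infty$, and the integrated density of states is equivalent to $C'E\exp\{-c_1'E^{-1}-c_2'E^{-1/2}\}$ as $E\downarrow0$. The powers in the prefactors depend neither on the intensity nor on the profile of the obstacles. As a consequence, the principal Dirichlet eigenvalue of a large box satisfies a Gumbel limit law with an elementary centering.

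## 1. Introduction.

A particle diffusing among random traps survives for a long time by staying in a large region without traps, called a clearing. In the annealed regime the medium is averaged, and it supplies a clearing around the starting point. In the quenched regime the medium is frozen, and the particle must use the best clearing within reach. Ben Arous, Molchanov and Ramírez [4], following a scheme from [3], connected the two regimes by averaging the survival probability over a growing box.

One quantity governs every stage of this transition: the probability of finding a clearing with a given principal eigenvalue. In dimension one it is explicit, and [4] obtains limit laws with explicit normalizations. For higher dimensions, Remark 1 of [4] names the tail of the principal eigenvalue as the missing ingredient.

For Poissonian obstacles, the leading term of the logarithm of this tail comes from the work of Donsker and Varadhan [9]; see also Nakao [13]. Sznitman's enlargement of obstacles ([18], Chapter 4) reduces the error in the exponent to a smaller power. The optimal clearing is known to be close to a ball [5, 6, 8, 16, 17], and [19] proves a deconcentration estimate for the principal eigenvalue. Corrections to the leading term have been studied nonrigorously by instanton methods [12, 15]. To our knowledge, the published upper and lower bounds in dimensions $d\ge2$ still differ by a stretched exponential factor. In this paper we obtain asymptotic equivalents in dimension two.

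Let us explain where the prefactors come from. A circular clearing of radius $R$ has a volume cost $\nu\pi R^2$ and a boundary cost $\sigma R$. Its boundary fluctuates, and the $n$th Fourier mode has stiffness $n+1+O(1/n)$, against $n$ for a straight periodic boundary. About $R$ modes are active, so this discrepancy produces a factor $\prod_{n\le R}n/(n+1)\asymp R^{-1}$. The density of clearings per unit area and unit radius should thus be proportional to $R^{-1}e^{-\nu\pi R^2-\sigma R}$. The difficulty is that the boundary is a strongly interacting system with no small parameter, whose free energy is needed up to $o(1)$.

Three observations make this possible. A planar curve can be bent without being stretched, so a change of variables determines the stiffness of the boundary without any knowledge of its microscopic structure. If the eigenfunction is frozen on an inner circle, the obstacles become positively associated, and a second change of variables then gives decay of correlations along the boundary. Finally, the frozen values can be released by a Gaussian integral, whose determinant contains the prefactor.

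The use of changes of variables to obtain rigidity and Gaussian behavior is borrowed from the theory of Coulomb gases [2, 11]. The gradient bound of Lemma 2 follows Alt and Caffarelli [1]. Coarse graining combined with Faber–Krahn stability, as in Lemma 5, goes back to [6, 16, 17]. The covariance inequality at the end of Lemma 9 is Newman's [14], and the expansion of the cloud in Section 6.3 is related to the one in [19].

Section 2 contains the statements. In Section 3 we introduce two Gibbs measures on the obstacles and prove rough estimates for them. Section 4 shows that the boundary of the clearing is rigid. Section 5 analyzes the measure with frozen values, and Section 6 computes the density of clearings. The theorems are deduced in Section 7.

## 2. Notation and results.

Let $\omega=\{z_i\}$ be a Poisson process on $\mathbb R^2$ of intensity $\nu>0$, with law $\mathbb P$ and expectation $\mathbb E$. Let $W\ge0$ be smooth, radial, compactly supported and not identically zero. By scaling, we may assume that its support lies in the unit disc. Put $V=V_\omega=\sum_iW(\cdot-z_i)$. The *quenched survival probability* is
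$$p(z,t,\omega):=E_z\exp\Big\{-\int_0^tV_\omega(B_s)\,ds\Big\},$$
where $B$ is Brownian motion with generator $\Delta$. The *integrated density of states* $N(E)$ is the limiting number, per unit area, of Dirichlet eigenvalues of $-\Delta+V$ not exceeding $E$ in a large square. We write $J_n$ for the Bessel functions and $j$ for the first positive zero of $J_0$. Thus $j^2/R^2$ is the principal Dirichlet eigenvalue of a disc of radius $R$.

THEOREM 1. *There are constants $A>0$ and $\sigma\in\mathbb R$, depending on $\nu$ and $W$, such that with $R=j/\sqrt E$, as $E\downarrow0$,*
$$N(E)=A\,R^{-2}\exp\{-\nu\pi R^2-\sigma R\}\,\big(1+O(R^{-1/20})\big).$$

THEOREM 2. *With the same constants, and with $R=(j^2t/(\nu\pi))^{1/4}$, as $t\to\infty$,*
$$\mathbb E\,p(0,t,\omega)=\frac{4\pi^2\sqrt\nu}{j^2}\,e^{\sigma^2/(16\pi\nu)}A\;R\,\exp\{-2\nu\pi R^2-\sigma R\}\,\big(1+O(R^{-1/20})\big).$$

The same two constants describe the quenched side.

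THEOREM 3. *Write the principal Dirichlet eigenvalue of $-\Delta+V$ in $(0,n)^2$ as $j^2/\rho_n^2$. For every real $x$,*
$$\lim_{n\to\infty}\mathbb P\big(\nu\pi\rho_n^2+\sigma\rho_n+2\log\rho_n-\log(An^2)\le x\big)=\exp\{-e^{-x}\}.$$

REMARK 1. No smallness or largeness of $\nu$ or $W$ is assumed. The constants $A$ and $\sigma$ are obtained as limits, not in closed form. The proof uses dimension two, rotation invariance and the smoothness of $W$. It does not cover hard obstacles or the lattice model of [4].

Throughout, $R$ is a large parameter and $\alpha:=\sqrt\nu$. A quantity is *negligible* if it is $O(R^{-K})$ for every $K$. An event is *overwhelming* if its complement has negligible probability. We write $X\prec Y$, or $X=O_\prec(Y)$, if $\{|X|\le R^\delta Y\}$ is overwhelming for every $\delta>0$. The symbols $\lesssim$ and $\asymp$ hide constants. In expressions such as $H^C$ the exponent is an absolute constant.

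Besides standard elliptic estimates, we use two published results.

**(FK)** [7]. For every bounded open $\Omega\subset\mathbb R^2$, with principal Dirichlet eigenvalue $\lambda_1(\Omega)$, there is a disc $B$ of the same area such that
$$|\Omega|\lambda_1(\Omega)/(\pi j^2)-1\ge c\,(|\Omega\triangle B|/|\Omega|)^2.$$

**(GK)** [10]. Let $\mu,\mu'$ have positive densities $g,g'$ with respect to a Poisson process on a bounded region. Set $r(z,\omega)=g(\omega\cup z)/g(\omega)$, and define $r'$ likewise. If $r(z,\omega)\le r'(z,\omega')$ whenever $\omega\subset\omega'$, then $\mu'$ stochastically dominates $\mu$. If $r$ is increasing in $\omega$, then increasing functions are positively correlated under $\mu$.

## 3. Gibbs measures on the obstacles.

We first define the two measures. We then derive a gradient bound and a comparison principle by local modifications of the cloud, and use them to locate the boundary of the clearing roughly.

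3.1. *The torus and the cylinder.* For $\ell\asymp R$ and $\kappa\asymp1/R$, give the cylinder $(\mathbb R/\ell\mathbb Z)\times\mathbb R$ the flat metric $e^{2\kappa y}(dx^2+dy^2)$. Areas, discs, divergences and translates of $W$ refer to this metric, except in integrals written with $dx$ or $dy$. If $\ell=2\pi\rho$ and $\kappa=1/\rho$, the map $(x,y)\mapsto z_0+\rho e^{\kappa(y+ix)}$ is an isometry onto the punctured plane. We call it the *chart* $(z_0,\rho)$.

For a function $u$, let $\bar u(y)$ be its mean over $x$ and let $\eta:=u-\bar u$. Fourier series are written $h=\sum_kh_ke^{ikx}$, with $k\in(2\pi/\ell)\mathbb Z$. Set $\mathcal E_\omega(w):=\int(|\nabla w|^2+V_\omega w^2)$. Both measures below are proportional to $e^{-U(\omega)}\,\mathbb P(d\omega)$.

*The torus measure.* The points live on the flat square torus $T$ of side $R^{10}$. Let $t=\nu\pi R^4/j^2$, let $\lambda=j^2/\rho^2$ be the lowest eigenvalue of $-\Delta+V$, and put $U=t\lambda$. Let $u>0$ be the ground state with $\|u\|_2^2=t$. Emptying a disc of radius $R+1$ gives
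$$\mathbb Ee^{-U}\ge\exp\{-2\nu\pi R^2-CR\}.\tag{1}$$
Hence $U\le3\nu\pi R^2$ is overwhelming. On this event $\lambda\lesssim R^{-2}$, and $\sup u\lesssim R$ because $u\le e^{\lambda R^2}e^{R^2\Delta}u$.

*The cylinder measure $\mu_f$.* Let $L\asymp R^{4/7}$. The points live on $\{-L/2<y<2L\}$. For a smooth function $f(x)$, let $Q(f)=Q_\omega(f)$ be the minimum of $\mathcal E_\omega$ over functions on $\{|y|\le L\}$ equal to $f$ at $y=-L$ and to $0$ at $y=L$. Let $u$ be the minimizer, extended by zero to $y>L$. For $f>0$ put $U=Q(f)$ and $Z(f)=\mathbb Ee^{-U}$. In this setting we put $\lambda=0$.

In both cases $(-\Delta+V)u=\lambda u$ and $U$ is increasing in $\omega$. So both measures are dominated by $\mathbb P$. On the cylinder, Green's formula gives
$$Q_{\omega\cup z}(f)-Q_\omega(f)=\int W(\cdot-z)\,u_\omega u_{\omega\cup z}.\tag{2}$$
The right-hand side decreases in $\omega$ and increases in $f$. By (GK), $\mu_f$ is positively associated and stochastically decreasing in $f$.

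On the cylinder, or in a given chart, let $G(H)$ be the event that

(a) no point has $y<-H$;

(b) every disc of radius $H^{1/5}$ centered in $\{y\ge H\}$ contains a point;

(c) every unit disc contains at most $\log H$ points.

On the torus, $\{y\ge H\}$ is the complement of a disc. On the cylinder, (b) concerns only centers with $y\le L$. The event $G(H)$ increases with $H$, and $H$ will always lie between a positive power of $R$ and $R^{0.99}$. By domination, (c) is overwhelming.

On $G(H)$, a Brownian particle in $\{y\ge H\}$ is killed within time $H^{2/5}$ with probability at least $cH^{-2/5}$. The resulting killing rate $cH^{-4/5}$ is much larger than $R^{-2}$. Let $w$ solve $(-\Delta+V)w=\lambda'w$ with $\lambda'\lesssim R^{-2}$, and let it vanish on the outer boundary if there is one. The Feynman–Kac formula and elliptic estimates give
$$|w|+|\nabla w|\lesssim e^{-cH^{3/5}}\sup|w|\qquad\text{on }\{y\ge2H\}.\tag{3}$$

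We also need a crude Poincaré inequality. If a square $B$ of side $b\ge1$ contains a point, then
$$\int_Bw^2\lesssim b^3\int_{3B}(|\nabla w|^2+Vw^2).\tag{4}$$

The charts, rectangles and vector fields used below depend on finitely many parameters, with Lipschitz constants polynomial in $R$. A union bound over a net therefore makes the overwhelming estimates simultaneous in these parameters. In particular, they apply in random charts.

Fix $0<\varepsilon\le1/100$ and put $\beta=\varepsilon/20$, $\gamma=\beta/5$ and $s=R^{\gamma/2}$.

3.2. *Local modifications.* Lemmas 1–4 hold for both measures.

LEMMA 1. *Divide a region $B$ into $n$ cells, and let $A(\omega)$ be the union of the empty ones. For a union $A'$ of cells, let $U^{A'}$ be the supremum of $U(\omega')$ over configurations which agree with $\omega$ outside $B$ and have no point in $A'$. With overwhelming probability, for all $A'$,*
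$$U(\omega)+\nu|A(\omega)|\le U^{A'}+\nu|A'|+n+\log^2R.$$
*Areas are counted inside the region where the points live.*

PROOF. Condition on the points outside $B$, and let $m=\min_{A'}(U^{A'}+\nu|A'|)$. The conditional partition function is at least $e^{-m}$. Each of the $2^n$ possible values $A$ of $A(\omega)$ has Poisson probability at most $e^{-\nu|A|}$. So the inequality fails with probability at most $2^ne^{-n-\log^2R}$. □

LEMMA 2. *We have $\sup|\nabla u|\prec1$. Moreover, $u\prec1$ within distance $2$ of the points of $\omega$.*

PROOF. Let $B$ be a disc of radius $r\ge10$, and let $w$ be obtained by replacing $u$ in $B$ with its harmonic extension. Remove the points within distance $1$ of $B$. The energy of $w$ is then at most $U-X$, where
$$X=\int_B|\nabla(u-w)|^2+\int_BVu^2.$$
On the torus, take $r\le cR$. Then $\|w\|_2^2\ge t-CRr^2\sqrt X$, so normalizing $w$ costs at most $Cr^2\sqrt X/R$. In both cases, Lemma 1 with a single cell gives $X\lesssim r^2+\log^2R$.

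Let $a(r)$ be the quadratic mean of $|\nabla u|$ on $B$. Since $|\nabla w|^2$ is subharmonic in $B$, we get $a(r/2)\le a(r)+C\log R$. On the torus, $a(cR)\lesssim1$. On the cylinder, where we use this lemma only for constant $f\asymp L$, we have $u\lesssim L-y$. So at heights $y\ge-3L/4$, Caccioppoli's inequality gives $a((L-y)/20)\lesssim1$. By iteration, $a(10)\prec1$.

Now (4) and the mean value inequality give $u\prec1$ near each point of $\omega$. Hence $|\Delta u|\prec1$, and the gradient bound follows. For $y<-3L/4$, and at bounded distance from $y=L$, the boundary gradient estimate applies directly. □

LEMMA 3. *With overwhelming probability the following holds for $s\le m\le R^{0.98}$. If $B(z,ms)$ lies in the region where the points live and $u\le m$ on it, then $B(z,s)$ contains a point.*

PROOF. Suppose that $u\le m$ on $B(z,2r)$, with $r\le R^{0.99}$. Divide the square $B$ of side $r$ centered at $z$ into cells of side about $b$. Let $\chi$ be a cutoff supported in $B(z,2r)$ and equal to $1$ within distance $1$ of $B$. By the equation for $u$, passing from $u$ to $(1-\chi)u$ increases $\mathcal E_\omega-\lambda\|\cdot\|_2^2$ by $\int u^2|\nabla\chi|^2\lesssim m^2$. Lemma 1 with $A'=\varnothing$ yields
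$$|A(\omega)|\lesssim m^2+(r/b)^2+\log^2R.\tag{5}$$

Take $b=s^{1/4}$ and $r=mb$, with $m\ge s^{1/2}$. The empty cells then form a fraction $O(b^{-2})$ of $B$. On the other cells $u\prec b$, by Lemma 2. The mean value inequality gives $u(z)\le m/2$.

Thus we can halve the bound on $u$ by shrinking the radius by $2mb$. Repeating this, we get $u\le s^{1/2}$ on $B(z,2s)$. Now (5) with $r=b=s$ and $m=s^{1/2}$ shows that $B$ is not empty. □

3.3. *Barriers.* Write $y_-=\max(-y,0)$.

LEMMA 4. *Let $R^\varepsilon\le D\le R^{1-\varepsilon}$, with $D\le L$ on the cylinder. With overwhelming probability the following holds for $\delta\le D$. If $|u-\alpha D|\le\delta$ on $\{y=-D\}$ and $u\le1$ on $\{y=D\}$, then*
$$|u-\alpha y_-|\le\delta+CDR^{-\beta}\qquad\text{on }\{|y|\le D\}.$$

PROOF. Put $M=D^{1/2}$, $b=D^{1/3}$, $r=DR^{3\beta}$ and $\tilde u=(u-M)_+$. On $B=\{|x-x_0|\le r,\ |y|\le D\}$ consider the harmonic functions
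$$\psi^\pm=-\alpha y\pm\big[\delta+M+\alpha R^{-\beta}(y+D)+DR^\beta r^{-2}\big((x-x_0)^2+D^2-y^2\big)\big].$$
Since $u\prec D$ in $B$, we have $\psi^-\le\tilde u\le(\psi^+)_+$ on $\partial B$. Also,
$$|\nabla\psi^+|^2\le(1-R^{-\beta})\nu,\qquad(1-R^{-\beta})|\nabla\psi^-|^2\ge\nu.\tag{6}$$
Let $w^+=\min(\tilde u,(\psi^+)_+)$, $w^-=\max(\tilde u,\psi^-)$ and $\mathcal J(w)=\int_B(|\nabla w|^2+\nu\mathbf 1_{w>0})$. We claim that
$$\mathcal J(\tilde u)\le\mathcal J(w^\pm)+O_\prec\big(rM+(r/b)^2+r^4/R^2\big).\tag{7}$$

Apply Lemma 1 with cells of side about $b$. As a competitor take $w^\pm+\chi\min(u,M)$ in $B$, where $\chi$ equals $1$ on $\partial B$ and vanishes at distance $M$ from it. Let $A'$ consist of the cells within distance $2$ of its support. The layer along $\partial B$ costs $O_\prec(rM)$, and normalization on the torus costs $O_\prec(r^4/R^2)$. By Lemma 2, the cells within distance $2$ of $\{\tilde u>0\}$ are empty. The cells within distance $2$ of $\{\psi^\pm=0\}$ have total area $O(rb)$. Therefore
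$$|A'|-|A(\omega)|\le|\{w^\pm>0\}|-|\{\tilde u>0\}\cap B|+O(rM),$$
which proves (7). If $B$ reaches below $y=-L/2$ on the cylinder, this inequality persists, because $\psi^+>0$ there.

The function $\varphi=|\tilde u-w^\pm|$ vanishes on $\partial B$, so $\int_B\nabla\psi^\pm\cdot\nabla\varphi=0$. In the two cases this gives
$$\mathcal J(\tilde u)-\mathcal J(w^+)=\int_B|\nabla\varphi|^2+\int_{\{\psi^+\le0<\tilde u\}}(\nu-2\nabla\psi^+\cdot\nabla\varphi),$$
$$\mathcal J(\tilde u)-\mathcal J(w^-)=\int_B|\nabla\varphi|^2-\nu|\{\tilde u=0<\psi^-\}|.$$
On the last set, $\nabla\varphi=\nabla\psi^-$ almost everywhere. By (6), both expressions are at least $R^{-\beta}\int_B|\nabla\varphi|^2$.

Let $m=\sup\varphi$. By Lemma 2, $\varphi\ge m/2$ on a horizontal segment of length $mR^{-o(1)}$. Integrating along vertical lines gives $m^3/D\prec\int_B|\nabla\varphi|^2$. Now (7) yields $(m/D)^3\prec R^{-6\beta}$. We conclude by evaluating $\psi^\pm$ at $x=x_0$. □

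Lemmas 2 and 3 convert such bounds into geometry. Suppose that $ms\ge R^\varepsilon$, that $u\le m$ on $\{y\ge0\}$, that $u\ge\alpha y_--m$ on $\{-D\le y\le0\}$, and that no point has $y<-D$. Then, outside a negligible event,
$$G(3ms)\text{ holds.}\tag{8}$$

3.4. *A first approximation.* Let $u_R$ be the positive multiple of $J_0(j|z|/R)\mathbf 1_{|z|\le R}$ with $\|u_R\|_2^2=t$. Its slope at the boundary is $\alpha$.

LEMMA 5. *With overwhelming probability:*

(i) *On the cylinder, for constant $f$ with $|f-\alpha L|\le R^\varepsilon$, the event $G(LR^{-4\gamma})$ holds.*

(ii) *On the torus, $|\rho-R|\lesssim R^{3/4}$. Moreover, there is a $z_0$ such that $\|u-u_R(\cdot-z_0)\|_\infty\prec R^{39/40}$ and $G(R^{0.98})$ holds in the chart $(z_0,\rho)$.*

PROOF. Part (i) follows from Lemma 4 with $D=L$, and (8).

For (ii), tile $T$ by squares of side about $R^{1/3}$. There are at most $\exp\{CR^{4/3}\log R\}$ unions $A$ of tiles with $|A|\le4\pi R^2$. By (1) and a union bound, every such union which is empty satisfies
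$$U+\nu|A|\le2\nu\pi R^2+R^{3/2}.$$
This forces $|A|\le3\pi R^2$, so the inequality also holds for the union of all empty tiles.

By Lemma 2, this union contains $\Omega=\{u>R^{1/2}\}$. Being small, it misses a horizontal and a vertical closed geodesic. So $\Omega$ may be regarded as a planar set. By (4), the other tiles contribute $O(R^3)$ to $\|u\|_2^2$. Using $(u-R^{1/2})_+$ as a test function, we get $\lambda_1(\Omega)\le\lambda(1+CR^{-1/2})$. Hence
$$t\lambda_1(\Omega)+\nu|\Omega|\le2\nu\pi R^2(1+CR^{-1/2}).$$
By (FK), $\rho=R+O(R^{3/4})$ and $|\Omega\triangle B(z_0,R)|\lesssim R^{7/4}$ for some $z_0$.

Lemma 2 then gives $u\prec R^{7/8}$ outside this disc, so $w=(u-R^{9/10})_+$ is supported in it. We have $\|w\|_2^2\ge t(1-CR^{-1/10})$ and $\|\nabla w\|_2^2\le t\lambda$. The spectral gap of the disc gives $\|w-u_R(\cdot-z_0)\|_2^2\lesssim R^{4-1/10}$. With the gradient bound, this implies the uniform estimate. Lemmas 2 and 3 now give $G(R^{0.98})$, as in (8). □

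## 4. Rigidity of the boundary.

The aim of this section is the following result.

PROPOSITION 1. *Let $0<\varepsilon\le1/100$.*

(i) *Under the torus measure, with overwhelming probability, $G(R^{2\varepsilon})$ holds in the chart $(z_0,\rho)$ for some $z_0$.*

(ii) *Under $\mu_f$, the event $G(R^{2\varepsilon})$ is overwhelming, uniformly over $\|f-\alpha L\|_\infty\le R^\varepsilon$.*

4.1. *Changes of variables.* For a $C^1$ vector field $v=(v_1,v_2)$ put
$$S_v:=\sum_i\big(\operatorname{div}v(z_i)-v(z_i)\cdot\nabla_{z_i}U\big),\qquad\nabla_{z_i}U=-\int\nabla W(\cdot-z_i)u^2.$$
Multiply the equation for $u$ by $v\cdot\nabla u$ and integrate. This gives
$$S_v=\sum_i\operatorname{div}v(z_i)-\int\mathcal T_v+\lambda\int u^2\operatorname{div}v-\sum_i\int\Sigma_i^vu^2,\tag{9}$$
where, in local Euclidean coordinates,
$$\mathcal T_v=|\nabla u|^2\operatorname{div}v-2\nabla u\cdot Dv\,\nabla u,$$
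$$\Sigma_i^v(z)=(v(z)-v(z_i))\cdot\nabla W(z-z_i)+W(z-z_i)\operatorname{div}v(z).$$
On the cylinder with constant $f$, if $v$ does not vanish at $y=\pm L$, one must add $\int_{y=-L}v_2u_y^2\,dx-\int_{y=L}v_2u_y^2\,dx$ to the right-hand side of (9).

Call the symmetric part of $Dv$ the *strain*. Both $\mathcal T_v$ and $\Sigma_i^v$ are controlled by the strain alone, the latter because $W$ is radial. By conformal invariance,
$$\int\mathcal T_v=\int\big[(u_y^2-u_x^2)(\partial_xv_1-\partial_yv_2)-2u_xu_y(\partial_yv_1+\partial_xv_2)\big]\,dx\,dy.\tag{10}$$

If $v$ has compact support in the region where the points live, integration by parts gives, for smooth functions $F$ of the configuration,
$$E_\mu[FS_v]=-E_\mu\sum_iv(z_i)\cdot\nabla_{z_i}F.\tag{11}$$

LEMMA 6. *Let $v$ be such a field, with support of area $O(R^2)$, and let $\|Dv\|_*^2=\int\sup_{B(z,2)}|Dv|^2$. In the settings of Lemma 5, $S_v\prec\|Dv\|_*$.*

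PROOF. Let $\Phi(z)=z+\tau v(z)$ with $\tau=\pm c/\|Dv\|_*$. On the cylinder this means the exponential map. It is a diffeomorphism, and changing variables gives
$$E_\mu\Big[e^{U(\omega)-U(\Phi\omega)}\prod_i\det D\Phi(z_i)\Big]=1.$$
So the logarithm of the integrand is at most $\log^2R$ with overwhelming probability.

Bound $U(\Phi\omega)$ from above with the test function $u\circ\Phi^{-1}$. On the cylinder, first cut $u$ off at $y=L/2$, which is harmless by (3). Taylor expansion and Lemma 2 show that the logarithm is at least $\tau S_v-O_\prec(\tau^2\|Dv\|_*^2)$. On the torus, the normalization multiplies a term of size $O_\prec(|\tau|R\|Dv\|_*)$ by $1+O(|\tau|\|Dv\|_*/R)$, which stays within this error. Using both signs of $\tau$ completes the proof. □

4.2. *Bending.* Let $h$ be a real trigonometric polynomial of mean zero with frequencies $|k|\le1/a$. Let $g$ be its primitive of mean zero. Define a field $v^0$ by
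$$v_1^0+iv_2^0=ig'(x+iy)-\kappa g(x+iy)\qquad(y\le0),$$
$$v^0=e^{-2\kappa y}(-\Psi_y,\Psi_x),\quad\Psi=g+\kappa gy+\tfrac12(g''+2\kappa^2g)y^2\qquad(y\ge0).$$
The two formulas agree to first order at $y=0$. The field is conformal for $y\le0$ and divergence free for $y\ge0$. In particular, its strain vanishes on $\{y=0\}$.

To obtain $v$, cut off $\Psi$ between $y=a$ and $y=2a$. For $y\le0$, multiply $v^0$ by a cutoff $\chi(y)$ which increases from $0$ to $1$ on $[-2a,-a]$. For $y\le0$ we have
$$v_2^0=\phi:=\sum_kh_k\phi_k(y)e^{ikx},\qquad\phi_k(y)=\cosh ky-\kappa k^{-1}\sinh ky.$$
Put $I_h(y):=\int(\eta_y\phi-\eta\phi_y)\,dx$.

In the settings of Lemma 5, on $G(H)$ we have
$$|\eta|\prec H\quad\text{on }\{y\le-2H\}.\tag{12}$$
Indeed, $u\prec H$ at $y=-2H$, by (3) and Lemma 2. On the cylinder, (12) follows by the maximum principle. On the torus, subtract the harmonic extension in the disc $\{y\le-2H\}$. Then use that $-\Delta-\lambda\ge cR^{-2}$ on Dirichlet functions with zero circular means.

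LEMMA 7. *Let $4H\le a\le cR$, with $a\le L/5$ on the cylinder. In the settings of Lemma 5, on $G(H)$,*
$$I_h(-a)\prec(H^2/a^2+\lambda aH)\|h\|_1+a^{-1/2}\|h\|_2.$$

PROOF. Since $\kappa\ell\lesssim1$, we have $\|\kappa g\|_p\lesssim\|h\|_p$ for $p=1,2$. By Bernstein's inequality, the derivatives of $v$ of order $m\le2$ have $L^p(dx)$ norm $O(a^{-m}\|h\|_p)$. The same holds for their suprema over unit distances. Thus $\|Dv\|_*\lesssim a^{-1/2}\|h\|_2$, and for $|y|\le3H$ the strain has $L^1(dx)$ norm $O(Ha^{-2}\|h\|_1)$.

We evaluate (9). The region $y>2H$ contributes negligibly, because $v$ is divergence free there and (3) holds. By Lemma 2, the first, second and last terms receive $O_\prec(H^2a^{-2}\|h\|_1)$ from the layer $|y|\le2H$. In the third term we may subtract $\bar u^2$, since $\operatorname{div}v$ has mean zero in $x$. By (12), that term is $O_\prec(\lambda aH\|h\|_1)$.

By (10), what remains is
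$$\int\chi'(y)\big[(u_y^2-u_x^2)v_2^0+2u_xu_yv_1^0\big]\,dx\,dy.$$
Insert $u=\bar u+\eta$. The term without $\eta$ vanishes. The quadratic term is $O_\prec(H^2a^{-2}\|h\|_1)$, since $|\nabla\eta|\prec H/a$ on the support of $\chi'$. In the linear term, integrate by parts in $x$ and use $\partial_xv_1^0=\phi_y$. We obtain
$$S_v=2\int\chi'\,\bar u'\,I_h\,dy+O_\prec\big((H^2/a^2+\lambda aH)\|h\|_1\big).\tag{13}$$
On $[-2a,-a]$ we have $-\bar u'\asymp1$ and $I_h'=-\lambda e^{2\kappa y}\int\phi\eta\,dx\prec\lambda H\|h\|_1$. Lemma 6 finishes the proof. □

4.3. *The iteration.* Write $J_n(r)=(r/2)^nF_n(r)/\Gamma(n+1)$. For real $n\ge1$ and $0\le r\le3$ we have $F_n(r)\ge c$. The power series shows that $\partial_n^m\partial_r^{m'}(F_n-1)=O(n^{-1-m})$. Put
$$m_n:=1+jJ_n'(j)/J_n(j)=n+1+O(1/n).\tag{14}$$
Then $m_1=0$. Also, $m_n-1$ is the minimum of $\int_0^1(w'^2+n^2r^{-2}w^2-j^2w^2)\,r\,dr$ over $w(1)=1$. So $m_n$ is strictly increasing, and $m_n\asymp n$ for $n\ge3/2$.

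PROOF OF PROPOSITION 1. By stochastic monotonicity, it suffices to prove (ii) for constant $f$. We start from Lemma 5 and show that $G(H)$ improves to $G(HR^{-\gamma/3})$ whenever $H\ge R^{2\varepsilon}$. On the torus, the center will move by $O_\prec(H)$. A bounded number of such steps proves the proposition. Put $D=HR^{3\gamma}$.

*Nonconstant modes.* For $y\le-2H$ we have $\eta=\sum_{k\ne0}c_ke_k(y)e^{ikx}$, where
$$e_k(y)=\frac{\sinh k(y+L)}{\sinh kL}\ \ \text{(cylinder)},\qquad e_k(y)=\frac{J_n(je^{\kappa y})}{J_n(j)},\ n=|k|/\kappa\ \ \text{(torus)}.$$
Thus $I_h(-a)=\ell\sum_k\bar h_kc_k\mathsf w_k$, with the Wronskian
$$\mathsf w_k=(e_k'\phi_k-e_k\phi_k')(-a)=e_k'(0)+\kappa+\lambda\int_{-a}^0e^{2\kappa y}e_k\phi_k\,dy.$$
Here $e_k'(0)+\kappa$ equals $k\coth kL+\kappa$ on the cylinder and $\kappa m_n$ on the torus.

Take a smooth even dyadic partition of unity $\{\chi_b\}$ in $k$, with $\chi_b$ supported where $|k|\asymp1/b$. On the cylinder, the last piece has $b\asymp L$ and covers all $|k|\lesssim1/L$. On the torus, the pieces cover $n\ge2$ and vanish for $n\le3/2$. Fix $(x_0,y_0)$ with $-2D\le y_0\le-D/2$. By (12), the pieces of $\eta(x_0,y_0)$ with $b\le D/\log^2R$ have a negligible sum.

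For each other piece take $a=bR^{-\gamma}$ and
$$\ell\bar h_k=e^{ikx_0}\chi_b(k)e_k(y_0)/\mathsf w_k,\qquad k\ne0.$$
Then $I_h(-a)$ is exactly that piece of $\eta(x_0,y_0)$. By the formulas above, and since $\lambda a\ll1/b$, the $m$th derivative of $\chi_be_k(y_0)/\mathsf w_k$ in the real variable $k$ is $O(b^{1+m})$ for $m\le2$. Poisson summation gives $\|h\|_1\lesssim b$ and $\|h\|_2\lesssim\sqrt b$. By Lemma 7, the piece is
$$O_\prec\big(H^2R^{2\gamma}/b+HR^{-\gamma}+R^{\gamma/2}\big)=O_\prec(HR^{-\gamma}).$$
There are $O(\log R)$ pieces, so their sum obeys the same bound.

*The remaining modes on the torus.* The modes $n=1$ equal $-z'\cdot\nabla\bar u$ for a vector $z'\prec H$. Moving the center to $z_0+z'$ absorbs them, with an error $O_\prec(H^2/R)$. Also, $\bar u=u(z_0)J_0(j|z-z_0|/\rho)$, so Lemma 5 gives $\bar u(-D)=\alpha D(1+O(R^{-1/50}))$. In the new chart, therefore,
$$|u-\alpha D|\prec HR^{-\gamma}\quad\text{on }\{y=-D\}.\tag{15}$$

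*The constant mode on the cylinder.* Here $\bar u$ is affine for $y\le-2H$. Take $v=(0,\chi(y)e^{-2\kappa y})$, where $\chi$ is compactly supported in $(-L/2,2L)$ and equals $1$ on $[-L/4,3L/2]$. The points above $3L/2$ form a Poisson process, so
$$\sum_i\operatorname{div}v(z_i)=-\nu\ell+O_\prec((\ell/L)^{1/2}).$$
The layer $|y|\le2H$ contributes $O_\prec(\kappa H\ell)$ to (9). Below it, $\int(u_y^2-u_x^2)\,dx$ does not depend on $y$. Evaluating at $y=-L/2$ shows that it equals $\ell\bar u'^2+O_\prec(\ell H^2/L^2)$. By (10) and Lemma 6,
$$|\bar u'^2-\nu|\prec H^2/L^2+\kappa H+(\ell L)^{-1/2}.$$
Since $\bar u(-L)=\alpha L+O(R^\varepsilon)$, we obtain (15) again.

In both cases, (15) and Lemma 4 give $|u-\alpha y_-|\prec HR^{-\gamma}$ on $\{|y|\le D\}$. Now (8), with $m=HR^{-0.9\gamma}$, gives $G(HR^{-\gamma/3})$. □

## 5. The cylinder measure.

From now on, $R\in[R_0,4R_0]$ and $L=R_0^{4/7}$, with $R_0$ large. We take $H=R^\varepsilon$, where $\varepsilon>0$ is as small as is needed to absorb the factors $H^C$. Let $\mathcal X$ be the space of real trigonometric polynomials of mean zero with frequencies $|k|\le L^{-1}\log^2R$. We first determine how $Z$ depends on the boundary data. We then prove decay of correlations, and use it to determine how $Z$ depends on the radius.

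5.1. *Gaussian response.* Define
$$\Lambda_k^{\rm f}:=-\frac{\phi_k'(-L)}{\phi_k(-L)}=\frac{k\sinh kL+\kappa\cosh kL}{\cosh kL+\kappa k^{-1}\sinh kL}.$$

LEMMA 8. *Uniformly over $\xi\in\mathcal X$ with $\|\xi\|_\infty\le H^2$,*
$$Z(\alpha L+\xi)=Z(\alpha L)\exp\Big\{-\ell\sum_k\Lambda_k^{\rm f}|\xi_k|^2+O(R^{-1/10})\Big\}.$$

PROOF. Work under $\mu=\mu_{\alpha L+\tau\xi}$, with $0\le\tau\le1$. Take $a=L/\log^2R$ and $h_k=\xi_k/\phi_k(-L)$. Since $\phi_k(-L)\ge1$, we have $\|h\|_1\le\ell^{1/2}\|\xi\|_2\le\ell H^2$.

By Proposition 1, $G(H^4)$ is overwhelming. On it, the maximum principle and elliptic estimates give $u+|\nabla u|\lesssim H^C$ for $y\ge-3H^4$. They also give $|\eta|\lesssim H^C$ and $\bar u'=-\alpha+O(H^C/L)$ for $y\le-2H^4$, where $I_h$ is constant. With these bounds, the computation leading to (13) yields
$$S_v=-2\alpha I_h(-L)+O(H^C\ell/L^2).$$
Both $S_v$ and $I_h(-L)$ have second moments polynomial in $R$, and $E_\mu S_v=0$ by (11). Hence $E_\mu I_h(-L)=O(H^CR^{-1/7})$. At $y=-L$ we have $\phi=\xi$ and $\eta=\tau\xi$. Therefore
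$$\frac d{d\tau}\log Z(\alpha L+\tau\xi)=2E_\mu\int\xi\,\eta_y(x,-L)\,dx=-2\tau\ell\sum_k\Lambda^{\rm f}_k|\xi_k|^2+O(H^CR^{-1/7}).$$
Integrate over $\tau$. □

5.2. *Decay of correlations.* Let $f=\alpha L$ and $l:=(RL)^{1/2}\log R$.

LEMMA 9. *Let $F_1,F_2$ be bounded by $1$. Suppose that they depend only on the points with $|y|\le L/8$ lying over two arcs at distance at least $2l\log^2R$. Then their covariance under $\mu_f$ is negligible.*

PROOF. Fix $K$ and $x_0$, and put
$$\vartheta(\zeta)=\Big(R^{-K}+\sum_{n\in\mathbb Z}\operatorname{sech}\frac{\zeta-x_0-n\ell}{l}\Big)^{-1}.$$
On the real axis $c\le\vartheta\le R^K$. Moreover, $\vartheta\asymp1$ near $x_0$, and $\vartheta\ge R^K/2$ at distance at least $l\log^2R$ from $x_0$. If $x$ is real and $|\zeta-x|\le l$, the terms of the sum have arguments in $[-1,1]$, so $|\vartheta(\zeta)|\asymp\vartheta(x)$.

Let $v_1+iv_2=i\vartheta(x+iy)$. This field is conformal. By Cauchy's estimates, and since $L/l^2\ll\kappa$, for $|y|\le2L$ we have
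$$v_2=\vartheta(x)(1+o(1)),\qquad\operatorname{div}v=2\kappa v_2-2\operatorname{Im}\vartheta'=2\kappa\vartheta(x)(1+o(1)).$$
Let $J=-u_y(\cdot,-L)$. Comparison with the empty configuration gives $J\ge\alpha/2$. Define
$$Y=\sum_{y_i\le3L/2}\big(\operatorname{div}v(z_i)-\kappa\vartheta(x_i)\big)+\int v_2(x,-L)J^2\,dx-\sum_i\int\Sigma_i^vu^2.$$
We claim that $Y$ is increasing on $G(H)$. A configuration lying between two elements of $G(H)$ belongs to $G(H)$, so it suffices to add one point $z=(x,y)$.

Let $u^*$ be the new minimizer. Then $w=u-u^*\ge0$ has zero boundary values and solves $(-\Delta+V)w=W(\cdot-z)u^*$. If $y>3L/2$, nothing changes. Otherwise the first sum increases by $(1+o(1))\kappa\vartheta(x)$. If $y>3H$, the other changes are negligible by (3).

So let $y\le3H$ and put $m=u^*(z)$. At horizontal distance more than $L\log^2R$ from $z$, both $w$ and $\nabla w$ are negligible. Within that distance, $\vartheta\asymp\vartheta(x)$. Since $V\lesssim\log R$, Harnack's inequality on unit scales holds with constant $e^{C\sqrt{\log R}}=R^{o(1)}$. So does the weak Harnack inequality for the supersolution $w$.

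The function $J$ increases pointwise. Since $Q(f)=f\int J\,dx$, formula (2) shows that the second term of $Y$ increases by at least $R^{-o(1)}\vartheta(x)m^2/L$, up to a negligible error.

In the third term, $|\Sigma_i^v|\lesssim\kappa\vartheta(x_i)$ and $u\lesssim H$ near the points. The new point contributes at most $R^{o(1)}\kappa\vartheta(x)m^2$. For the old points, the weak Harnack inequality and integration of the equation for $w$ give
$$\sum_{y_i\le4H}\int_{B(z_i,1)}w\le R^{o(1)}\int Vw\le R^{o(1)}\int W(\cdot-z)u^*\le R^{o(1)}m.$$
Altogether, $Y$ increases by at least
$$\vartheta(x)\big[\kappa/2+R^{-o(1)}m^2/L-R^{o(1)}\kappa(Hm+m^2)\big].$$
This is positive, because $\kappa H^2L$ is bounded by a negative power of $R$. The claim follows.

On $G(H)$ we have $|Y|\le R^{K+C}$. Extend $Y$ to a bounded increasing function by taking the supremum of $Y(\omega')$ over $\omega'\subset\omega$ in $G(H)$, and the value $-R^{K+C}$ if there is no such $\omega'$. With $\chi$ as for the constant mode in Section 4.3, formula (9) gives, on $G(H)$,
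$$S_{\chi v}=\kappa\sum_{y_i\le3L/2}\vartheta(x_i)+Y+\sum_{y_i>3L/2}\operatorname{div}(\chi v)(z_i)+\text{negligible}.$$

Let $F=\sum_i\varphi(z_i)$, where $\varphi\ge0$ is a smooth cutoff of $\{|x-x_0|\le1,\ |y|\le L/8\}$. The last sum above is independent of $F$. The extension of $Y$ is positively correlated with $F$. Since $G(H)$ is overwhelming, (11) gives
$$\kappa\operatorname{Cov}\Big(F,\sum_{y_i\le3L/2}\vartheta(x_i)\Big)\le\operatorname{Cov}(F,S_{\chi v})+1\le R^C,$$
with $C$ independent of $K$. By positive association, the covariance of $F$ with the number of points at horizontal distance at least $l\log^2R$ from $x_0$ is $O(R^{C+1-K})$.

As $K$ is arbitrary, the numbers $N_1,N_2$ of points in the two regions of the statement have negligible covariance. The functions $2N_i\pm F_i$ are increasing. Hence $|\operatorname{Cov}(F_1,F_2)|\le4\operatorname{Cov}(N_1,N_2)$. □

5.3. *Dependence on the radius.* In the plane, with the chart $(0,R)$, put
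$$\mathcal Z(R):=\mathbb E\big[e^{-Q(\alpha L)};\ \text{no point has }y<-L/2\big].$$

PROPOSITION 2. *On $[R_0,4R_0]$, the function $\log\mathcal Z(R)+\nu\pi R^2$ differs from an affine function by $O(R_0^{-1/10})$.*

PROOF. In this proof $H=R_0^\varepsilon$. Let $Q^\circ$ be defined like $Q(\alpha L)$, with the zero boundary condition moved to $y=3H$. Let $e^{F(\ell,\kappa)}$ be the expectation of $e^{-Q^\circ}$ for a Poisson process on $\{|y|<4H\}$, and let $\mu^\circ$ be the corresponding Gibbs measure.

We have $Q^\circ\ge Q$, with a negligible difference on $G(H)$. By Proposition 1, $\mu^\circ$ is therefore at negligible total variation distance from a marginal of $\mu_{\alpha L}$. So it satisfies Lemma 9. For the same reason,
$$\log\mathcal Z(R)=-\nu\pi R^2e^{-8H/R}+F(2\pi R,1/R)+\text{negligible}.$$
The first term is $-\nu\pi R^2$ plus an affine function plus $O(H^3/R)$. It remains to study $F$.

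Call an observable *local* if it is a fixed function of the points over an arc of length $O(L\log^2R)$. Over a unit arc, $u$ and $\nabla u$ are local up to errors with negligible moments. To see this, impose zero boundary values at horizontal distance $L\log^2R$. The number of points has Poisson tails, so the observables below may be truncated at a power of $R$ before Lemma 9 is applied.

*Variation of $\ell$.* Lengthen the cylinder by stretching only the arc $0\le x\le1$, and pull back to fixed coordinates. The derivative $S$ of the logarithm of the Gibbs weight involves only the points, $u$ and $\nabla u$ at bounded distance from this arc. So $S$ is local up to a negligible error, and its expression does not depend on $\ell$.

By translation invariance, any local observable $F_1$ can be placed on the opposite side of the cylinder. Then $\partial_\ell E_{\mu^\circ}F_1=\operatorname{Cov}(F_1,S)$ is negligible. Thus expectations of local observables do not depend on $\ell$, up to negligible errors. Since $\partial_\ell F=E_{\mu^\circ}S$, the function $F$ is affine in $\ell$ up to a negligible error.

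*Variation of $\kappa$.* In the coordinates $(x,y)$, the intensity is $\nu e^{2\kappa y}$ and the potential is $\tilde V=e^{2\kappa y}V$. The distance between nearby points $\zeta=x+iy$ and $\zeta'$ is
$$2\kappa^{-1}e^{\kappa(y+y')/2}\,|\sin(\kappa(\zeta-\zeta')/2)|.$$
So each point contributes $O(H^m)$ to $\partial_\kappa^m\tilde V$, for $m=1,2$. We have $\partial_\kappa F=E_{\mu^\circ}S'$, where
$$S'=\sum_i2y_i-\int\partial_\kappa\tilde V\,u^2\,dx\,dy-\nu\ell\int_{-4H}^{4H}2ye^{2\kappa y}\,dy.$$
This is an integral over $x$ of observables which are local up to negligible errors. Hence $\ell^{-1}\partial_\kappa F$ does not depend on $\ell$, up to a negligible error.

Next, $\partial_\kappa^2F=\operatorname{Var}(S')+E_{\mu^\circ}\partial_\kappa S'$. On $\{|y|\le5H\}$ we always have $u\lesssim H$, so the contribution of a unit arc to $S'$ has second moment $O(H^C)$. Lemma 9 then gives $\operatorname{Var}(S')\lesssim\ell\,lH^C$. Also,
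$$\partial_\kappa u=-(-\partial_x^2-\partial_y^2+\tilde V)^{-1}(u\,\partial_\kappa\tilde V).$$
Restricted to $\{|y|\le5H\}$, this inverse has norm $O(H^2)$, because of the boundary condition at $y=3H$. So $|E_{\mu^\circ}\partial_\kappa S'|\lesssim\ell H^C$.

Taylor's formula at $\kappa_0=1/R_0$ now gives, for a number $a_0$ independent of $R$,
$$F(2\pi R,1/R)=F(2\pi R,\kappa_0)+2\pi R\,a_0\,(1/R-\kappa_0)+O(lH^C/R).$$
The first two terms are affine in $R$ up to a negligible error, and $l/R=R^{-3/14+o(1)}$. □

## 6. The density of clearings.

We now work in the plane, with the chart $(0,R)$. Here $G(H)$ refers only to the points in $B(0,3R-H)$, and (b) only to the discs contained in this ball. On $G(H)$, let $\lambda=j^2/\rho^2$ be the principal Dirichlet eigenvalue of $-\Delta+V$ in $B(0,2R)$. Let $u$ be the eigenfunction with $\bar u(-L)=\alpha L$, and let $\mathbf c$ be the barycenter of $u^2$. Put
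$$X:=\pi(\rho^2-R^2),\qquad b:=R\log(\rho/R).$$

PROPOSITION 3. *There are $A>0$ and $\sigma\in\mathbb R$ with the following property. For every small $\varepsilon>0$, uniformly over intervals $I\subset[-1,1]$ with $|I|\gtrsim R^{-1/20}$,*
$$\frac\nu{4\pi}\mathbb E\big[e^{-\nu|\mathbf c|^2/4};\,X\in I,\ G(R^\varepsilon)\big]=\frac{\nu A}{R^2}\,e^{-\nu\pi R^2-\sigma R}\int_Ie^{-\nu X}dX\;\big(1+O(R^{-1/20})\big).$$

The Gaussian weight in $\mathbf c$ fixes the position of the clearing. The proof occupies the next three subsections.

6.1. *Reduction to the cylinder.* By domain monotonicity and (3), $|\rho-R|\lesssim H$. The inequality $-\Delta u\le\lambda\sup u$ and (3) give $u\lesssim(H/R)\sup u$ on $\{y\ge-4H\}$. As in (12), the same bound holds for $|\eta|$ on $\{y\le-2H\}$. There $\bar u$ is a multiple of $J_0(j|z|/\rho)$. Our normalization thus gives
$$\sup u\asymp R,\qquad u\lesssim H\ \text{ on }\{y\ge-4H\},\qquad|\eta|\lesssim H\ \text{ on }\{y\le-2H\}.\tag{16}$$

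For $|k|=n\kappa$ put $\Lambda^{\rm i}_k:=\kappa(m_n-1)$ and $\Lambda^{\rm d}_k:=k\coth kL$. For $\xi\in\mathcal X$ put
$$\mathcal F(\xi):=Q(\alpha L+\xi)+\ell\sum_k\Lambda^{\rm i}_k|\xi_k|^2.$$
This is a polynomial of degree two in $\xi$.

LEMMA 10. *On $G(H)$ the following statements hold.*

(i) *The quadratic part of $\mathcal F$ is $(1+O(H/L))\,\ell\sum_k(\Lambda^{\rm d}_k+\Lambda^{\rm i}_k)|\xi_k|^2$.*

(ii) $\min\mathcal F=\nu\ell L^2/(L+b)+O(R^{-1/10})$.

(iii) *The minimizer $\xi^\circ$ satisfies $\|\xi^\circ\|_\infty\lesssim H$ and $|\xi^\circ_\kappa|^2=\nu|\mathbf c|^2/4+O(R^{-1/10})$.*

PROOF. Compare $Q(\xi)$ with the problems without potential which have a zero boundary condition at $y=-2H$ and at $y=3H$. With (3), this gives (i).

Let $\xi^*=\eta(\cdot,-L)$. By (16), it belongs to $\mathcal X$ up to a negligible error. On $\{|y|\le L\}$ write $u=u^0+w$, where $u^0$ is the minimizer for $Q(\alpha L+\xi^*)$. Up to negligible errors, $w$ has zero boundary values, and $(-\Delta+V)w=\lambda u$. Hence $0\le w\lesssim\lambda L(L^2-y^2)$, and
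$$|w_y(\cdot,-L)|\lesssim L^2/R^2,\qquad\mathcal E_\omega(w)=\lambda\int uw\lesssim L^5/R^3\lesssim R^{-1/7}.\tag{17}$$
The Bessel expansion in the inner disc shows that the Fourier coefficients of $\eta_y(\cdot,-L)$ are
$$\big(\Lambda^{\rm i}_k+O(L/R^2)\big)\,\xi_k^*.\tag{18}$$

The $L^2(dx)$ gradient of $\mathcal F$ at $\xi^*$ is the projection on $\mathcal X$ of $2(\Lambda^{\rm i}\xi^*-u^0_y(\cdot,-L))$. By (17) and (18), its norm is $O(\ell^{1/2}L^2/R^2)$. By (i), the Hessian is at least $c/L$. Therefore
$$\mathcal F(\xi^*)-\min\mathcal F\lesssim L^5/R^3,\qquad\Big(\sum_k|\xi_k^\circ-\xi_k^*|^2\Big)^{1/2}\lesssim L^3/R^2.\tag{19}$$

Let $\hat u$ be the Bessel function $\bar u$, continued up to $|z|=\rho$ and extended by zero. Subtract the identities
$$\mathcal E_\omega(u)-\lambda\|u\|_2^2=0,\qquad\|\nabla\hat u\|_2^2-\lambda\|\hat u\|_2^2=0.$$
By (18), the disc $\{y<-L\}$ contributes $\ell\sum_k\Lambda^{\rm i}_k|\xi_k^*|^2+O(H^2L/R)$ to the difference. On $\{y>-L\}$ we have $\lambda\int(u^2-\hat u^2)=O(H^3L/R)$, by (16) and because $\eta$ has zero circular means. By (17) and its analogue for $\hat u$, the two energies in this region are $Q(\alpha L+\xi^*)$ and $\nu\ell L^2/(L+b)$, up to $O(R^{-1/7})$. With (19), this proves (ii).

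Write the modes $n=1$ of $\eta$ as $-z'\cdot\nabla\bar u$, where $|z'|\lesssim H$. Then $|\xi_\kappa^*|=\frac12\alpha|z'|(1+O(L/R))$. Expanding $u^2$ and integrating by parts gives $\int zu^2=z'\int u^2+O(R^3H^2)$. So $\mathbf c=z'+O(H^2/R)$. Now (iii) follows from (19), since $\dim\mathcal X\lesssim R^{3/7}\log^2R$. □

6.2. *The Gaussian integral.* Define a measure and a weight on the real line by
$$\mathcal N_H(dX):=e^{\nu X}\,\mathbb E\big[e^{-\nu|\mathbf c|^2/4};\,X\in dX,\ G(H)\big],\qquad\Gamma(X):=\exp\Big\{\frac{\nu\ell Lb}{L+b}-\nu X\Big\}.$$
For $|X|\le RH^C$, Taylor expansion gives
$$\Gamma(X)=\exp\Big\{-\frac{\nu X^2}{\ell L}\big(1+O(L/R)\big)+O(R^{-1/10})\Big\}.\tag{20}$$

LEMMA 11. *There is an affine function $a(R)$ on $[R_0,4R_0]$, independent of $\varepsilon$, such that*
$$\int\Gamma\,d\mathcal N_H=\Theta\,\big(1+O(R^{-1/10})\big),\qquad\Theta:=R^{-3/2}e^{-\nu\pi R^2-a(R)}.$$

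PROOF. We compute in two ways the quantity
$$\mathbb E\Big[\mathbf 1_{G(H)}\int_{\|\xi\|_\infty\le H^2}e^{-\mathcal F(\xi)-|\xi_\kappa|^2}\,d\xi\Big],\qquad d\xi=\prod_{k>0}d^2\xi_k,$$
where $\xi$ ranges over $\mathcal X$. Both results hold up to a factor $1+O(R^{-1/10})$.

First integrate over $\xi$. The Gaussian law proportional to $e^{-\mathcal F}$ is centered at $\xi^\circ$. Its pointwise variance is $O(\log^2R)$, and the variance of $\xi_\kappa$ is $O(L/R)$. So the restriction on $\|\xi\|_\infty$ has a negligible effect, and $|\xi_\kappa|^2$ may be replaced with $|\xi^\circ_\kappa|^2$. The error in Lemma 10(i) changes the determinant by a factor $1+O((H/L)\dim\mathcal X)$. By Lemma 10, the result is
$$e^{-\nu\ell L}\prod_{k>0}\frac\pi{2\ell(\Lambda^{\rm d}_k+\Lambda^{\rm i}_k)}\ \int\Gamma\,d\mathcal N_H.$$

Now take the expectation first, using Lemma 8. We have $\Lambda^{\rm f}_\kappa+\Lambda^{\rm i}_\kappa=\kappa-\kappa=0$, and $\Lambda^{\rm f}_k+\Lambda^{\rm i}_k\ge\kappa m_n$ for $n\ge2$. So the resulting Gaussian law for $\xi$ has pointwise variance $O(\log R)$, and gives negligible mass to $\{\|\xi\|_\infty>H^{1/2}\}$. For an upper bound, drop $G(H)$ but keep the absence of points below $y=-L/2$. For a lower bound, restrict to $\|\xi\|_\infty\le H^{1/2}$ and apply Proposition 1(ii). The two bounds agree, and give
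$$\mathcal Z(R)\,\pi\prod_{k>\kappa}\frac\pi{2\ell(\Lambda^{\rm f}_k+\Lambda^{\rm i}_k)}.$$

Thus $\int\Gamma\,d\mathcal N_H=e^{\nu\ell L}\mathcal Z(R)\,\Pi\,(1+O(R^{-1/10}))$, where
$$\Pi=2\ell(\Lambda^{\rm d}_\kappa+\Lambda^{\rm i}_\kappa)\prod_{k>\kappa}\frac{\Lambda^{\rm d}_k+\Lambda^{\rm i}_k}{\Lambda^{\rm f}_k+\Lambda^{\rm i}_k}.$$
The product may be extended to all frequencies at negligible cost.

Put $\theta=L/R$ and $q=e^{-2\theta}$. For $k=n\kappa$, a direct calculation gives
$$\frac{\Lambda^{\rm d}_k+k}{\Lambda^{\rm f}_k+k}=\frac{n\coth n\theta+1}{n+1}=\frac{1+q^n}{1-q^n}\Big(1-\frac{h(n\theta)}{n+1}\Big),\qquad h(x)=\frac2{e^{2x}+1}.$$
By (14), $\Lambda^{\rm i}_k=k+O(\kappa/n)$. Furthermore, $\Lambda^{\rm d}_k\ge\kappa/\theta$ and $\Lambda^{\rm f}_k+k=\kappa(n+1)(1+O(\min(n\theta,1)))$. It follows that
$$\Pi=8\pi\prod_{n\ge2}\frac{n+1}{m_n}\ \prod_{n\ge1}\frac{1+q^n}{1-q^n}\ \prod_{n\ge1}\Big(1-\frac{h(n\theta)}{n+1}\Big)\ \big(1+O(\theta^{1/2})\big).$$

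The first product converges, by (14). By Gauss's identity, the second is the reciprocal of $\sum_{n\in\mathbb Z}(-1)^nq^{n^2}$. By Poisson summation it equals $(\theta/2\pi)^{1/2}e^{\pi^2/(8\theta)}$, with negligible relative error.

Split the third product at $n_0\asymp\theta^{-1/2}$. For $n\le n_0$ the factors are $(1+O(\theta))\,n/(n+1)$, and their product is $(1+O(\theta^{1/2}))/n_0$. The logarithm of the remaining product is
$$-\int_{n_0\theta}^\infty\frac{h(x)}x\,dx+O(\theta^{1/2})=\log(n_0\theta)+\text{const}+O(\theta^{1/2}).$$
Hence, for an absolute constant $c_0>0$,
$$\Pi=c_0\,(L/R)^{3/2}e^{\pi^2R/(8L)}\big(1+O(\theta^{1/2})\big).$$
Since $L$ is fixed on $[R_0,4R_0]$, Proposition 2 completes the proof. □

6.3. *Removing the smoothing.* For $|\tau|\lesssim RH$ let
$$T_\tau(z)=z\,\big(1+\tau/(\pi|z|^2)\big)^{1/2},\qquad|z|>R/2.$$
This map preserves area and increases the area of the central hole by $\tau$. Hence $\mathbb P(T_\tau B)=e^{-\nu\tau}\mathbb P(B)$ for events $B\subset G(H)$. Also, $T_\tau G(H)\subset G(H^7)$. For (c) we use that seven unit discs cover a disc of radius two.

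Let $\Phi$ equal $T_\tau$ on $\{y\ge-3H\}$, and the matching dilation inside. Use $u\circ\Phi^{-1}$, cut off by means of (3), as a test function for $T_\tau\omega$. A dilation preserves the Dirichlet integral, so the energy changes by $O(|\tau|H^C/R)$. The squared norm is multiplied by $1+\tau/(\pi\rho^2)+O(|\tau|H^C/R^3)$. The same argument applies to $T_{-\tau}$. Thus, up to a negligible error,
$$X(T_\tau\omega)=X(\omega)+\tau+O(|\tau|H^C/R).\tag{21}$$

In particular, the Rayleigh quotient of the test function is optimal up to a factor $1+O(|\tau|H^C/R^3)$. By (3) and the min–max principle, the spectral gap is at least $c\lambda$. So the normalized test function is within $O((|\tau|H^C/R^3)^{1/2})$ of the new ground state in $L^2$. Again up to a negligible error, this gives
$$\mathbf c(T_\tau\omega)=\mathbf c(\omega)+O\big((|\tau|H^C/R)^{1/2}\big).\tag{22}$$

PROOF OF PROPOSITION 3. By (21), each unit interval of values of $X$ can be moved into $[-H^C,H^C]$. Since $|\mathbf c|\lesssim H^7$ on $G(H^7)$, Lemma 11 gives $\mathcal N_H(\mathbb R)\le e^{H^C}\Theta$. Let $\tau_0=(RL)^{1/2}H^{C'}$, with $C'$ a large absolute constant. By (20), the values $|X|>\tau_0/2$ contribute a negligible fraction of the integral in Lemma 11.

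For $|\tau|\le\tau_0$, the errors in (21) and (22) are $O(H^CR^{-3/28})$. Let $I^+$ and $I^-$ be $I$ enlarged and shrunk by $R^{-1/10}$. Up to factors $1+O(R^{-1/10})$,
$$\mathcal N_{H^{1/7}}(I^-+\tau)\le\mathcal N_H(I)\le\mathcal N_{H^7}(I^++\tau).$$
Multiply by $\Gamma(\tau)$, integrate over $|\tau|\le\tau_0$, and apply (20) and Lemma 11 with $\varepsilon/7$ and $7\varepsilon$. We get
$$\mathcal N_H(I)=|I|\,(\pi\ell L/\nu)^{-1/2}\,\Theta\,\big(1+O(R^{-1/20})\big).\tag{23}$$

Fix one small $\varepsilon$, and let $g(R)=\log\big(R^2e^{\nu\pi R^2}\mathcal N_{R^\varepsilon}([0,1])\big)$. This function does not involve $L$ or $R_0$. By (23), it is within $O(R_0^{-1/20})$ of an affine function on each interval $[R_0,4R_0]$.

Take $R_0=2^n$ and compare consecutive affine functions on their common interval. Their slopes differ by $O(2^{-21n/20})$ and their intercepts by $O(2^{-n/20})$. Summing, we obtain
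$$g(R)=\log(4\pi A)-\sigma R+O(R^{-1/20})$$
for some $A>0$ and $\sigma\in\mathbb R$. The proposition follows by applying (23) to subintervals of $I$ of length about $R^{-1/20}$. □

## 7. The annealed and quenched asymptotics.

We return to the torus $T$. Let $H=R^\varepsilon$ with $\varepsilon$ small. Let $\mathcal G$ be the event that $|\rho-R|\le R^{9/10}$ and that $G(H)$ holds in the chart $(z_0,\rho)$ for some $z_0$. Put
$$\mathfrak n(r):=2\pi\nu A\,r^{-1}e^{-\nu\pi r^2-\sigma r}.$$

7.1. *The law of the radius.* We claim that, for intervals $I\subset[R-R^{9/10},R+R^{9/10}]$ with $|I|\ge R^{-21/20}$,
$$\mathbb P(\mathcal G,\ \rho\in I)=|T|\int_I\mathfrak n(r)\,dr\;\big(1+O(R^{-1/20})\big).\tag{24}$$
We may assume that $|I|\asymp R^{-21/20}$. Pick $r\in I$, and apply the definitions of Section 6, with the chart $(0,r)$, to the translates $\omega-z$.

On $\mathcal G\cap\{\rho\in I\}$, the translate $\omega-z$ lies in $G(H^8)$ whenever $|z-z_0|\le H^2$. By (3) and the spectral gap, its Dirichlet eigenvalue is $\lambda$ and $\mathbf c(\omega-z)=\mathbf c(\omega-z_0)+z_0-z$, up to negligible errors. Here $|\mathbf c(\omega-z_0)|\lesssim H$. So the weight $\frac\nu{4\pi}e^{-\nu|\mathbf c(\omega-z)|^2/4}$ integrates to one over these $z$, up to a negligible error. Take expectations and use translation invariance. Proposition 3, for a slightly larger interval, gives the upper bound in (24).

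Conversely, suppose that $\omega-z\in G(H^{1/8})$, with its radius in a slightly smaller interval. This event depends only on the points in a ball around $z$. The other points are independent and satisfy the density and counting conditions with overwhelming probability. When they do, $\mathcal G\cap\{\rho\in I\}$ holds. For a given $\omega$, the weight integrates to at most one over such $z$, up to a negligible error. This gives the lower bound.

By Lemma 5 and Proposition 1, $\mathcal G^c$ contributes a negligible fraction of $\mathbb Ee^{-t\lambda}$. Moreover,
$$\nu\pi r^2+tj^2/r^2=2\nu\pi R^2+\nu\pi(r-R^2/r)^2.\tag{25}$$
So (24) implies, for every $K$,
$$\mathbb E[e^{-t\lambda};\mathcal G^c]=O\big(R^{-K}e^{-2\nu\pi R^2-\sigma R}\big).\tag{26}$$

7.2. *The survival probability.*

PROOF OF THEOREM 2. A Brownian path leaves a disc of radius $R^{10}/4$ before time $t$ with probability $O(e^{-cR^{16}})$. Up to this error,
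$$\mathbb E\,p(0,t,\omega)=|T|^{-1}\,\mathbb E\big(1,e^{t(\Delta-V)}1\big)_{L^2(T)}.$$
The inner product is at most $|T|e^{-t\lambda}$, so (26) disposes of $\mathcal G^c$. On $\mathcal G$, the spectral gap is at least $cR^{-2}$. By (16), the inner product then equals
$$e^{-t\lambda}\,\frac{4\pi\rho^2}{j^2}\,\big(1+O(H/R)\big),$$
since $4\pi\rho^2/j^2$ is the squared integral of the normalized ground state of a disc of radius $\rho$. By (24),
$$\mathbb E\,p(0,t,\omega)=\big(1+O(R^{-1/20})\big)\int_{|r-R|\le R^{9/10}}\frac{4\pi r^2}{j^2}\,e^{-tj^2/r^2}\,\mathfrak n(r)\,dr.$$
Apply Laplace's method, using (25) and $\int e^{-4\nu\pi x^2-\sigma x}dx=(2\sqrt\nu)^{-1}e^{\sigma^2/(16\pi\nu)}$. □

7.3. *The Lifshitz tail.*

PROOF OF THEOREM 1. Let $E=j^2/R^2$. Let $N_T(E')$ be the expected number of eigenvalues on $T$ not exceeding $E'$, divided by $|T|$. Take $E'=E+O(R^{-5})$.

On $\mathcal G$, only the lowest eigenvalue can be at most $E'$. On $\mathcal G^c$, there are at most $C|T|\mathbf 1_{\lambda\le E'}\le C|T|e^{t(E'-\lambda)}$ such eigenvalues. By (24) and (26),
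$$N_T(E')=AR^{-2}e^{-\nu\pi R^2-\sigma R}\big(1+O(R^{-1/20})\big).\tag{27}$$

To pass to the plane, let $\varphi_\pm$ be the indicator of $\{|x|\le\sqrt E\pm R^{-4}\}$ convolved with a Gaussian of standard deviation $R^{-6}$. Outside $[-R^{10}/8,R^{10}/8]$, the Fourier transform of $\varphi_\pm$ is $O(e^{-R^7})$ in every Schwartz seminorm. By finite propagation speed for the wave equation, the expected diagonal kernel of $\varphi_\pm(\sqrt{-\Delta+V})$ is the same on $T$ and on $\mathbb R^2$, up to $O(e^{-R^7})$. Both integrated densities of states grow at most linearly. Therefore
$$N_T\big((\sqrt E-2R^{-4})^2\big)-e^{-R^3}\le N(E)\le N_T\big((\sqrt E+2R^{-4})^2\big)+e^{-R^3},$$
and (27) concludes the proof. □

7.4. *The principal eigenvalue of a large box.*

PROOF OF THEOREM 3. Choose $R$ with $\nu\pi R^2+\sigma R+2\log R=\log(An^2)+x$, and put $E=j^2/R^2$. By Theorem 1, $n^2N(E)\to e^{-x}$.

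For $|E'-E|\le R^{-5}$, let $\mathsf q(E')$ be the probability that a square of side $R^{10}$ has principal Dirichlet eigenvalue at most $E'$. Dirichlet bracketing gives $\mathsf q(E')\le R^{20}N(E')$. For a lower bound use (24). On $\mathcal G$, a fraction $1-o(1)$ of the translations place the clearing at distance more than $R$ from the boundary of a fundamental square. For these, the Dirichlet condition changes the eigenvalue negligibly. Hence $\mathsf q(E')\sim R^{20}N(E)$.

Packing $(0,n)^2$ with such squares, at mutual distance greater than $2$, and using independence, we get
$$\limsup_{n\to\infty}\mathbb P(\rho_n\le R)\le\exp\{-e^{-x}\}.$$

For the converse, cover $(0,n)^2$ by $(1+o(1))n^2R^{-20}$ such squares, overlapping in strips of width $R^3$. By the IMS localization formula, the principal eigenvalue of $(0,n)^2$ is at least the smallest of their principal eigenvalues minus $CR^{-6}$. The events that these eigenvalues exceed $E+R^{-5}$ are increasing. By positive association of the Poisson process,
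$$\mathbb P(\rho_n\le R)\ge\big(1-\mathsf q(E+R^{-5})\big)^{(1+o(1))n^2R^{-20}}\longrightarrow\exp\{-e^{-x}\}.$$
The function $r\mapsto\nu\pi r^2+\sigma r+2\log r$ is increasing for large $r$, so the theorem follows. □
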